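\documentclass{amsproc}
\usepackage{amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}
\newcommand{\Pra}{\mathrm{Pr}}
\newcommand{\bv}{{\bf v}}
\newcommand{\bk}{{\bf k}}
\newcommand{\tn}[1]{|\!|\!|#1|\!|\!|}

\begin{document}

\title[Universal dynamics for the Rayleigh--B\'enard problem]{Strange attractors and universal dynamics for the classical Rayleigh--B\'enard problem}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider the Oberbeck--Boussinesq equations in a flat, horizontally periodic layer with stress-free plates, heated uniformly from below. The problem has no sources and no adjustable functions. It depends only on the Rayleigh number, the Prandtl number and two periods. We prove that these four numbers suffice to generate all finite dimensional dynamics, up to neutral phases. Given a smooth flow on a closed manifold $M$, for every sufficiently large Prandtl number there is an open set of the other three parameters with the following property. The equations have an exponentially attracting invariant manifold $M\times{\mathbb T}$, where ${\mathbb T}$ is a torus, and the motion on it is, after a time scaling, as close as we wish to the product of the given flow and a rotation. In particular, there are strange attractors with arbitrarily many positive Lyapunov exponents, arbitrarily close to the onset of convection.
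\end{abstract}

\maketitle

\section{Introduction}

Lorenz \cite{Lo} and Ruelle and Takens \cite{RT} proposed that the irregular motion of a steadily driven fluid is motion on a strange attractor. The standard example is Rayleigh--B\'enard convection, described by the Oberbeck--Boussinesq (OB) equations. In this paper we prove that the OB equations, in the unmodified form studied by Rayleigh, have such attractors.

The main result is more general. Take any smooth flow on any closed manifold. One can choose the Rayleigh number, the Prandtl number and the size of a rectangular periodicity cell so that the fluid reproduces this flow, to any accuracy, on an attracting invariant manifold. The manifold also carries neutral angular variables, such as the phases of the convection rolls.

We use the method of realization of vector fields (RVF), which goes back to Pol\'a\v cik \cite{Po}. The closest earlier work is that of Vakulenko \cite{V2}, see also \cite{V1,VS}. He realizes arbitrary vector fields in the two dimensional OB equations with large viscosity, by adding a heat source and a perturbation of gravity. Both are functions of the space variables, designed for the given field. Tao \cite{Ta} and Torres de Lizaur \cite{TL} realize finite dimensional dynamics in the Euler equations by designing a Riemannian manifold of high dimension. Much less is known for equations that cannot be designed. Tucker \cite{Tu} proved that Lorenz's three-mode truncation of the convection problem has a strange attractor. Recently Cadiot \cite{Ca} found a transverse homoclinic orbit, and hence a chaotic invariant set of saddle type, for the Kolmogorov flow. These two proofs are computer assisted.

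There are two difficulties. First, a vector field has infinitely many parameters, and we have four. Second, the usual amplitude equations near the onset of convection form a gradient system, in which rolls of different orientations exclude each other.

We overcome the first difficulty by making one period very long. Many orientations of rolls are then almost critical. For each of them, the mismatch between the critical wavelength and the box is the fractional part of a multiple of the long period. By Kronecker's theorem these fractional parts can be prescribed independently. Thus one real number supplies as many parameters as we need.

For the second difficulty we use the large scale mean flow that is possible between stress-free plates \cite{ZS}. We take one family of rolls at the threshold of the skewed-varicose instability \cite{BB,Mi}, and add $N$ weak families that are nearly parallel to each other. Their competition gives $N$ real unstable modes. The mean flow acts on all of them as a scalar feedback, and the mismatches determine the gains. This allows us to place the eigenvalues of the reduced system almost arbitrarily. We put them near suitably resonant points of the imaginary axis, obtain a large class of quadratic systems, and show that this class realizes all vector fields.

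In physical terms, the mean flow prevents any of the weak families from winning the competition, and its energy carries the prescribed dynamics as a slow modulation of several frequencies. The amplitude equations that we use are essentially classical \cite{SLB,NW,ZS}. The passage through quadratic systems and neural networks follows the ideas of \cite{V1,V2}. The realization of normal forms by a scalar feedback is known for delay equations \cite{FM,CL}.

Sections \ref{s:prob}--\ref{s:main} contain the problem, the method and the results. Sections \ref{s:ex}--\ref{s:amp} reduce the problem to amplitude equations, and Section \ref{s:man} reduces these to a finite dimensional system. We control its linear terms in Section \ref{s:con} and study the quadratic systems in Section \ref{s:quad}. The theorems are proved in Section \ref{s:proof}. One approximation estimate is left to the Appendix. The letters $c,C$ denote positive constants, independent of the Prandtl number, which may change from line to line.

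\section{Statement of the problem}\label{s:prob}

Let $\Omega=({\mathbb R}/L_1{\mathbb Z})\times({\mathbb R}/L_2{\mathbb Z})\times(0,\pi)$, with coordinates $x_1,x_2,x_3$, and let ${\bf e}=(0,0,1)$. The velocity $\bv$, the pressure $\varpi$ and the deviation $\theta$ of the temperature from the linear profile satisfy
\begin{equation}\label{OB}
\begin{gathered}
\Pra^{-1}\big(\bv_t+(\bv\cdot\nabla)\bv\big)=\Delta\bv-\nabla\varpi+R\theta{\bf e},\qquad \nabla\cdot\bv=0,\\
\theta_t+\bv\cdot\nabla\theta=\Delta\theta+v_3 .
\end{gathered}
\end{equation}
The plates are isothermal and stress-free:
\begin{equation}\label{BC}
\theta=v_3=\partial_3v_1=\partial_3v_2=0\qquad\text{at }x_3=0,\pi .
\end{equation}
The means of $v_1$ and $v_2$ are conserved, and we set them to zero. Here $\Pra$ is the Prandtl number and $\pi^4R$ is the usual Rayleigh number. In the infinite layer convection starts at $R_c=27/4$, with the wavenumber $k_c=1/\sqrt2$.

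\section{RVF method}\label{s:rvf}

Let $S^t$ be a smooth local semiflow in a Banach space, and let ${\mathcal M}$ be a compact invariant $C^k$ manifold on which $S^t$ is a flow. We call ${\mathcal M}$ \emph{$k$-attracting} if there are $\lambda_1\ge0$ and $\lambda_2>k\lambda_1$ such that, for $t\ge0$, the map $DS^t$ is $O(e^{-\lambda_2t})$ on the normal (quotient) bundle and $DS^{-t}$ is $O(e^{\lambda_1t})$ on $T{\mathcal M}$.

We use the persistence theorem \cite{Fe1,BLZ1,BLZ2} in the following form. A $k$-attracting manifold attracts a neighborhood exponentially. Every map that is $C^k$-close to $S^1$ near ${\mathcal M}$ has a $k$-attracting manifold that is $C^{k-1}$-close to ${\mathcal M}$ and is the maximal invariant set in a fixed neighborhood. In particular, if this map is the time-one map of a semiflow, the new manifold is invariant under that semiflow.

Let $Q$ be a smooth vector field on a closed Riemannian manifold $M$.

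\begin{definition}\label{def}
A semiflow \emph{realizes $Q$ with accuracy $(k,\delta)$} if it has a $k$-attracting manifold diffeomorphic to $M\times{\mathbb T}$, where ${\mathbb T}$ is a flat torus, on which it is given by
\begin{equation}\label{real}
\dot\xi=s\big(Q(\xi)+\tilde Q(\xi,\vartheta)\big),\qquad
\dot\vartheta=s\big(\omega+\tilde\omega(\xi,\vartheta)\big).
\end{equation}
Here $s>0$ and the vector $\omega$ are constants, and $\|\tilde Q\|_{C^k}+\|\tilde\omega\|_{C^k}<\delta$.
\end{definition}

The proof is a finite chain of implications of the form ``if one system realizes $Q$, then so does another''. Each of them preserves $\delta$ and lowers $k$ by a bounded amount. Since $k$ is arbitrary, we do not keep track of this loss. We use three rules.

(R1) \emph{Perturbation.} If a system of ordinary differential equations realizes $Q$, then so does every system close to it, with sufficiently many derivatives, on a large compact set. This is the persistence theorem.

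(R2) \emph{Elimination of stable variables.} Consider a center manifold whose complementary spectrum lies in the left half-plane \cite{He,HI}, or an attracting slow manifold of a fast--slow system \cite{Fe2}. Suppose that, after a scaling of variables and a passage to slow time, the reduced systems converge to a system that realizes $Q$. Then the full systems near the limit realize $Q$. Indeed, (R1) applies to the reduced systems, and the contraction towards the center or slow manifold dominates all their rates.

(R3) \emph{Addition of phases.} Suppose that a system realizing $Q$ is supplemented by an equation $\dot\phi=f$, where $\phi$ is an angle and $f$ depends only on the old variables. Then the new system realizes $Q$. The new direction has zero growth rate, so $k$-attraction is preserved. To obtain \eqref{real} we use the coordinate $\iota\phi$ with a small $\iota>0$.

Thus our tori will be products of circles of length at most $2\pi$. The bound on $\tilde Q$ then holds, a fortiori, in the ordinary angular coordinates.

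\section{Main results}\label{s:main}

\begin{theorem}\label{T1}
Let $Q$ be a smooth vector field on a closed manifold, and let $k\ge1$, $\delta>0$. There is a number $\Pra_0$ such that for every $\Pra\ge\Pra_0$ the semiflow of \eqref{OB}--\eqref{BC} realizes $Q$ with accuracy $(k,\delta)$ for a nonempty open set of triples $(R,L_1,L_2)$. On these sets $L_1$ is bounded, $L_2$ is of order $\Pra$, and $0<R-R_c\le C\,\Pra^{-2}$.
\end{theorem}

The invariant manifold attracts an open set of initial data in the whole phase space. No symmetry is imposed on the solutions.

\begin{theorem}\label{T2}
Let $\Gamma$ be a hyperbolic attractor of a smooth flow on a closed manifold, with an unstable bundle of dimension $n\ge1$. For every sufficiently large $\Pra$ and an open set of $(R,L_1,L_2)$, problem \eqref{OB}--\eqref{BC} has a compact attracting set ${\mathcal A}$ with the following properties. Along every trajectory in ${\mathcal A}$ the linearized semiflow expands an $n$-dimensional subspace at a uniform exponential rate. After a change of time, the $\xi$-component of the trajectory stays forever within a prescribed distance of a trajectory of $\Gamma$.
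\end{theorem}

For $\Gamma$ one can take a suspended Plykin or Smale--Williams attractor, or any transitive Anosov flow. Hence $n$ can be arbitrarily large while $R-R_c$ is arbitrarily small. The basin of ${\mathcal A}$ contains no stable steady or periodic solution.

\section{Existence and uniqueness}\label{s:ex}

Put $p=2\pi/L_1$ and $q=2\pi/L_2$. We extend $v_1,v_2$ evenly and $v_3,\theta$ oddly in $x_3$. Then $Z=(\bv,\theta)$ is a Fourier series with wave vectors
\[
\bk=(K,\ell)\ne0,\qquad K\in p{\mathbb Z}\times q{\mathbb Z},\quad \ell\in{\mathbb Z}.
\]
Our phase space consists of such series with $\nabla\cdot\bv=0$ and $\|Z\|=\sum_\bk|\hat Z(\bk)|<\infty$. It contains all $H^2$ data satisfying \eqref{BC} and the constraints. With the Leray projection ${\mathbb P}$, the problem becomes
\[
Z_t={\mathcal L}Z+{\mathcal B}(Z,Z),
\]
where ${\mathcal B}$ is symmetric and bilinear, and
\begin{align*}
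{\mathcal L}Z&=\big(\Pra\,(\Delta\bv+R\,{\mathbb P}(\theta{\bf e})),\ \Delta\theta+v_3\big),\\
{\mathcal B}(Z,Z)&=-\big({\mathbb P}\,\nabla\cdot(\bv\otimes\bv),\ \nabla\cdot(\bv\theta)\big).
\end{align*}
On a time interval $[0,t_0]$ we use the norm $\tn{Z}=\sum_\bk\sup_t|\hat Z(\bk,t)|$. Both norms are submultiplicative, and $\int_0^{t_0}|\bk|e^{-c|\bk|^2t}dt\le C\sqrt{t_0}$. The contraction principle, applied to Duhamel's formula, therefore gives a local semiflow. It is analytic in the initial data, and its solutions are smooth for $t>0$.

\section{Spectrum of the linear operator}\label{s:spec}

\subsection{Eigenvalues}

For $\ell=0$ only the horizontal velocity is present, and ${\mathcal L}=-\Pra|\bk|^2$. Let $\ell\ne0$. The temperature $e^{iK\cdot x}\sin\ell x_3$ drives the Stokes flow
\begin{equation}\label{stokes}
\bv[\theta]=R|\bk|^{-4}\big(i\ell K\cos\ell x_3,\ |K|^2\sin\ell x_3\big)e^{iK\cdot x}.
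\end{equation}
Put $\sigma(K,\ell)=-|\bk|^2+R|K|^2|\bk|^{-4}$. The part of the velocity orthogonal to \eqref{stokes} decays at the rate $\Pra|\bk|^2$. The other two eigenvalues solve
\[
(\lambda/\Pra+|\bk|^2)(\lambda+|\bk|^2)=R|K|^2|\bk|^{-2}.
\]
Up to factors $1+O(\Pra^{-1})$, uniform in $\bk$, they equal $-\Pra|\bk|^2$ and $\sigma(K,\ell)$. We call the latter the thermal eigenvalue. Its spectral projection is $(\bv,\theta)\mapsto(\bv[\theta],\theta)$, up to $O(\Pra^{-1})$.

For $R$ near $R_c$ and $|\ell|\ge2$ one has $\sigma\le-c|\bk|^2$. Moreover,
\begin{equation}\label{sig}
\sigma(K,1)=\frac{(R-R_c)|K|^2-(|K|^2-\frac12)^2(|K|^2+4)}{(1+|K|^2)^2}.
\end{equation}

\subsection{Choice of the periods}

Let $k_c/p\notin{\mathbb Z}$. For $0\le m<k_c/p$ the line $K_1=mp$ meets the critical circle $|K|=k_c$ at $K_2=\pm\kappa_m$, where
\[
\kappa_m=\sqrt{1/2-m^2p^2}.
\]
We call $p$ \emph{admissible} if these $\kappa_m$ are linearly independent over ${\mathbb Q}$. All but countably many $p$ are admissible. Indeed, a rational combination of $\kappa_0,\dots,\kappa_m$ with $m\ge1$ and a nonzero last coefficient is analytic on $(0,k_c/m)$, and its derivative is unbounded at the right end.

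Fix an admissible $p_*$, numbers $r,\beta>0$, and real numbers $\alpha_m$. We shall let $\Pra\to\infty$ in such a way that
\begin{equation}\label{lim}
p\to p_*,\quad \frac1{q\Pra}\to\beta,\quad \frac{2(R-R_c)}{9q^2}\to r,\quad
n_m-\frac{\kappa_m(p)}q\to\alpha_m
\end{equation}
for suitable integers $n_m$.

\begin{lemma}\label{kron}
Let $\delta_1>0$. For every sufficiently large $\Pra$ there is a nonempty open set of $(R,p,q)$ on which all quantities in \eqref{lim} are within $\delta_1$ of their limits.
\end{lemma}

\begin{proof}
Take $p=p_*$. By Kronecker's theorem the linear flow $t\mapsto(\kappa_mt)_m$ modulo $1$ is minimal. Hence its times of visit to any open set have bounded gaps. We can therefore choose $1/q$ at a bounded distance from $\beta\Pra$ so that the last condition holds for all $m$. Then we choose $R$. All the conditions are open.
\end{proof}

\subsection{Critical modes}

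Let ${\mathcal K}$ consist of $(0,k_c)$ and the vectors $(mp_*,\pm\kappa_m(p_*))$ with $m\ge1$. These vectors and their negatives will be called \emph{carriers}. For $K=(mp_*,\pm\kappa_m)\in{\mathcal K}$ put
\[
n_K=\pm n_m,\qquad \alpha_K=\pm\alpha_m,\qquad D_K=8K_2^2 .
\]
Fix a small $\delta_0>0$. A Fourier mode is \emph{critical} if $\ell=\pm1$ and its horizontal wave vector is $\pm(mp,(n_K+n)q)$ with $|nq|\le\delta_0$. Let $\Pi$ be the spectral projection for the thermal eigenvalues of the critical modes.

By \eqref{sig} and \eqref{lim} these eigenvalues have the form $q^2\lambda_{K,n}$, where
\begin{equation}\label{crit}
\lambda_{K,n}\to r-D_K(n+\alpha_K)^2,\qquad \lambda_{K,n}\le C-cn^2 .
\end{equation}
On the range of $1-\Pi$, the Fourier mode $\bk$ of $e^{t{\mathcal L}}$ is bounded by $Ce^{-\gamma_\bk t}$, where
\begin{equation}\label{rest}
\gamma_\bk\ge c|\bk|\ge cq .
\end{equation}
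Indeed, for $\ell\ne0$ one can take $\gamma_\bk=c|\bk|^2$. For $\ell=0$ one has $\gamma_\bk=\Pra|\bk|^2\ge q\Pra|\bk|$.

\section{Amplitude equations}\label{s:amp}

We write $Z=q(a+w)$, where $\Pi a=a$ and $\Pi w=0$, and we put $Y=qx_2$, $T=q^2t$. The temperature component of $a$ is
\[
\frac{2\sqrt2}{3}\sum_{K\in{\mathcal K}}A_K(Y)\,e^{i(mpx_1+n_Kqx_2)}\sin x_3+\text{c.c.},
\]
with $2\pi$-periodic functions $A_K$. We identify $a$ with the collection $A=(A_K)$, and we put $A_{-K}=\bar A_K$. The mean in $Y$ is denoted by $\langle\cdot\rangle$. Define
\[
\Lambda(t)=\frac{(1-t)^2(5+t)^2}{(5+t)^3-\frac{27}4(1+t)},\qquad
{\mathcal C}(\phi)=1+\Lambda(\cos\phi)+\Lambda(-\cos\phi).
\]
Then
\begin{equation}\label{Cval}
{\mathcal C}>1,\qquad {\mathcal C}(0)=2,\qquad {\mathcal C}(\pi/2)=673/473<3/2 .
\end{equation}
For $K,K'\in{\mathcal K}$ put $c(K,K)=1$, and put $c(K,K')={\mathcal C}(\phi)$ if $K\ne K'$ and $\phi$ is the angle between them. The \emph{amplitude system} is
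\begin{equation}\label{amp}
\begin{gathered}
\partial_TA_K=\Big(r+D_K(\partial_Y+i\alpha_K)^2-\sum_{K'\in{\mathcal K}}c(K,K')|A_{K'}|^2-iK_1V\Big)A_K,\\
\partial_YV=8\beta\sum_{K\in{\mathcal K}}K_1K_2\big(|A_K|^2-\langle|A_K|^2\rangle\big),\qquad\langle V\rangle=0 .
\end{gathered}
\end{equation}
We denote its cubic terms by ${\mathcal N}(A)$.

\begin{lemma}\label{symb}
The cubic form $-2\Pi{\mathcal B}(a,{\mathcal L}^{-1}{\mathcal B}(a,a))$ has a uniformly bounded Fourier symbol. For fixed harmonics of the functions $A_K$, this symbol tends to the symbol of ${\mathcal N}$ in the limit \eqref{lim}.
\end{lemma}

\begin{proof}
The field ${\mathcal B}(a,a)$ contains only $\ell=0,\pm2$. Hence
\begin{equation}\label{par}
\Pi{\mathcal B}(a,a)=0,
\end{equation}
and the bound follows from \eqref{rest}. If $\delta_0$ is small, three critical modes produce a fourth only when their carriers add up exactly to a carrier. Four plane vectors of equal length with zero sum form two opposite pairs. So the carrier $K$ is produced only by the triples $\{K,K',-K'\}$.

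Consider the terms with $\ell=\pm2$. In the limit the velocity is given by \eqref{stokes}, and $\Pi$ sees only the temperature equation. The critical velocity is $3(iK\cos x_3,\frac12\sin x_3)e^{iK\cdot x}$. Let $t$ be the cosine of the angle between two carriers $K^a,K^b$, and let $S=K^a+K^b$, so that $|S|^2=1+t$. Then
\[
\bv^a\cdot\nabla\theta^b=\tfrac34(1-t)e^{iS\cdot x}\sin2x_3 .
\]
This produces the temperature $\theta'=\frac34(1-t)\sigma(S,2)^{-1}e^{iS\cdot x}\sin2x_3$.

Suppose that $K^c$ and $K^c+S$ are carriers. Then $K^c\cdot S=-|S|^2/2$. The coefficient of $\sin x_3$ in $\bv[\theta']\cdot\nabla\theta^c$ is proportional to $K^c\cdot S+|S|^2/2$, so it vanishes. The same coefficient in $\bv^c\cdot\nabla(e^{iS\cdot x}\sin2x_3)$ equals
\[
-\tfrac32(1+K^c\cdot S)=-\tfrac34(1-t).
\]
Since $(1-t)^2/\sigma(S,2)=-\Lambda(t)$, each ordered triple contributes $-\frac89\cdot\frac9{16}\Lambda(t)=-\frac12\Lambda(t)$. We sum over the orderings and use $\Lambda(-1)=1$, $\Lambda(1)=0$. This gives the coefficients $c(K,K')$.

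For $\ell=0$ the symbol of ${\mathcal L}^{-1}{\mathcal B}$ is $O(\Pra^{-1}|\bk|^{-1})$. It survives in the limit only for opposite carriers, when $\bk=(0,nq,0)$. The resulting velocity is $(V(Y),0,0)$, where $\Pra\,q^2V''=q\,\partial_Y\overline{v_1v_2}$, and the slowly varying part of the Reynolds stress of $a$ is
\[
\overline{v_1v_2}=\tfrac89\cdot\tfrac92\sum_{K\in\pm{\mathcal K}}K_1K_2|A_K|^2 .
\]
This is the second equation in \eqref{amp}. Advection of the temperature by $V$ gives the term $-iK_1VA_K$.
\end{proof}

For finite $q$ only the harmonics $|n|\le\delta_0/q$ of $A_K$ are present. To work in a fixed space, we add the other harmonics as dummy variables that obey the linear part of \eqref{amp}. The next lemma is an approximation result of the type of \cite{Sch}. It is proved in the Appendix.

\begin{lemma}\label{approx}
Let $A(T)$ solve \eqref{amp} on $[0,1]$, with $\|A(T)\|\le C_0$. Let $a(0)=A(0)$ and $\|w(0)\|\le q^{1/2}$. Near the limit \eqref{lim} the solution $Z$ exists for $T\in[0,1]$, and
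\[
\|a(1)-A(1)\|+q^{-1/2}\|w(1)\|\to0 .
\]
Each Fourier coefficient of $\partial_T(a-A)$ at $T=1$ also tends to zero. The convergence is uniform for fixed $C_0$, and it holds for the complexified equations as well.
\end{lemma}

\begin{proposition}\label{transfer}
If \eqref{amp} realizes $Q$, then so does \eqref{OB}--\eqref{BC} for all parameters sufficiently near the limit \eqref{lim}.
\end{proposition}

\begin{proof}
Let ${\mathcal M}$ be the invariant manifold of \eqref{amp}. In the variables $(a,q^{-1/2}w)$ the maps for the time $T=1$ converge uniformly, on a complex neighborhood of ${\mathcal M}\times\{0\}$, to the map $(A(0),\cdot)\mapsto(A(1),0)$. By the Cauchy estimates they converge with all derivatives. The manifold ${\mathcal M}\times\{0\}$ is $k$-attracting for the limit map, so the persistence theorem applies.

Finitely many Fourier coefficients of $A$ embed ${\mathcal M}$ in a Euclidean space. Their time derivatives at $T=1$ converge, as functions of the initial data, with all derivatives. Hence the vector fields on the invariant manifolds converge as well.
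\end{proof}

\section{Finite dimensional invariant manifold}\label{s:man}

Take $K^0,\dots,K^N\in{\mathcal K}$ with distinct positive first components, and take a number $\rho>61/60$. Let $\tilde K=(K_1,-K_2)$ denote the mirror image of $K$. Put
\[
D_j=D_{K^j},\qquad d_j=(K^j_1)^2/D_j,\qquad C_j=c(K^j,K^0).
\]
We assume that
\begin{equation}\label{geo}
C_j<\rho,\qquad C_j<c(\tilde K^j,K^0),\qquad j=0,\dots,N.
\end{equation}
For $j=0$ this is automatic. For $1\le i,j\le N$ define
\begin{equation}\label{coef}
\begin{gathered}
g_{ji}=c(K^j,K^i)-C_jC_i,\qquad e_j=d_j-C_jd_0,\\
h_j=\frac{d_j}{d_0}\sqrt{\frac{\rho-C_j}{\rho-1}}-C_j,\qquad
g=d_0\Big(1-\frac1{60(\rho-1)}\Big)>0 .
\end{gathered}
\end{equation}
For $y_*>0$ consider the following system on ${\mathbb R}^N\times(0,\infty)$:
\begin{equation}\label{red}
\dot u_j=-j\Big(\sum_{i=1}^Ng_{ji}u_i+e_j(y-y_*)\Big),\qquad
\dot y=y\Big(\frac1g\sum_{i=1}^Nh_iu_i-(y-y_*)\Big).
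\end{equation}

\begin{lemma}\label{manif}
If \eqref{red} realizes $Q$, then \eqref{amp} realizes $Q$ for suitable $r,\beta>0$ and $\alpha_m$.
\end{lemma}

\begin{proof}
\emph{Step 1: scaling.} Let $\epsilon>0$ be small. Put
\[
r=\epsilon^2\rho,\qquad \beta=\epsilon^{-3}b,\qquad \alpha_{K^j}=\epsilon a_j .
\]
On all lines $K_1=mp_*$ that contain none of the $K^j$ we put $\alpha_m=1/2$. We call the amplitudes $A_{K^j}$ active, and write
\[
A_{K^j}=\epsilon\sqrt{X_j}\,\exp\big(i\vartheta_j+\epsilon^2H_j+i\epsilon\Phi_j\big),\qquad V=\epsilon\psi' .
\]
Here $X_j,\vartheta_j$ depend only on $T$, the real functions $H_j,\Phi_j,\psi$ have zero mean, and a prime denotes $\partial_Y$. The phases $\vartheta_j$ do not enter the equations for the other variables. By (R3) we may ignore them.

The subspace on which the inactive amplitudes vanish is invariant. There \eqref{amp} becomes
\begin{equation}\label{blow}
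\begin{aligned}
\partial_TX_j&=2\epsilon^2X_j\Big(\rho-D_ja_j^2-D_j\langle\Phi_j'^2\rangle-\sum_{i=0}^Nc(K^j,K^i)X_i+O(\epsilon^2)\Big),\\
\partial_TH_j&=D_j\big(H_j''-2a_j\Phi_j'-\Phi_j'^2+\langle\Phi_j'^2\rangle\big)+O(\epsilon^2),\\
\partial_T\Phi_j&=D_j\Phi_j''-K^j_1\psi'+O(\epsilon^2),\\
\psi''&=16b\sum_{j=0}^NK_1^jK_2^jX_jH_j+O(\epsilon^2).
\end{aligned}
\end{equation}
The remainders are analytic, contain at most first derivatives, and vanish when all $H_j$ vanish. The one in the first equation is at least quadratic in the $H_j$. Thus \eqref{blow}, together with the equations for the inactive amplitudes, is a smooth semilinear parabolic system, defined for all real $X_j$. Where all $X_j$ are positive, it describes \eqref{amp}.

\emph{Step 2: a degenerate equilibrium.} Choose $a_j$ with the sign of $K_2^j$ so that $D_ja_j^2=\rho-C_j$. There is an equilibrium at which $X_0=1$ and all other variables vanish. Its linearization is block triangular.

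An inactive amplitude $A_K$ gives the eigenvalues
\[
\epsilon^2\big(\rho-c(K,K^0)\big)-D_K(n+\alpha_K)^2,\qquad n\in{\mathbb Z}.
\]
They are negative for small $\epsilon$. The only case to check is $K=\tilde K^j$, $n=0$, and it follows from \eqref{geo}.

The variable $X_0$ gives $-2\epsilon^2$, and each of $X_1,\dots,X_N$ gives $0$. For $j\ge1$ the pair $(H_j,\Phi_j)$ gives $-D_j(n^2\pm2\epsilon a_jn)<0$, where $n\ne0$. Finally, on the $n$th harmonic of $(H_0,\Phi_0')$ the linearization is
\begin{equation}\label{mat}
-\begin{pmatrix}D_0n^2+2\epsilon^2&2D_0a_0\\
16b(K_1^0)^2K_2^0+2\epsilon^2D_0a_0n^2&D_0n^2\end{pmatrix}.
\end{equation}
Its trace is negative, and for small $\epsilon$ its determinant increases with $|n|\ge1$. We choose $b$ so that the determinant vanishes for $n=\pm1$. This $b$ has a positive limit as $\epsilon\to0$.

Hence the zero eigenvalue has multiplicity $N+2$, and the rest of the spectrum lies in the left half-plane. As center coordinates we take $X_1,\dots,X_N$ and the first Fourier coefficient $\zeta\in{\mathbb C}$ of $\psi$.

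\emph{Step 3: the center manifold.} Fix $\epsilon$, and treat $a_1,\dots,a_N,b$ as parameters. We apply the equivariant center manifold theorem with parameters \cite[Ch.~2]{HI}. By the symmetries $A_K\to-A_K$, the inactive amplitudes vanish on the center manifold. Translations in $Y$ rotate $\zeta$, so by (R3) we may ignore $\arg\zeta$. Put $E=2|\zeta|^2$. We claim that, to leading order,
\begin{equation}\label{LV}
\begin{aligned}
\partial_TX_j&=2\epsilon^2X_j\Big(\mu_j-\sum_{i=1}^Ng_{ji}X_i-e_jE\Big),\\
\partial_TE&=D_0E\Big(\mu_0+\sum_{i=1}^Nh_iX_i-gE\Big),
\end{aligned}
\end{equation}
where the coefficients differ from \eqref{coef} by $o(1)$ as $\epsilon\to0$. The small numbers $\mu_0,\dots,\mu_N$ can be varied independently by means of $b,a_1,\dots,a_N$.

Suppose that $X_1,\dots,X_N$, $E$ and the $\mu_j$ are of a small order $\eta$. Each time derivative on the center manifold then gains a factor $\eta$. To the order that we need, the eliminated variables therefore solve the steady equations. These equations depend regularly on $\epsilon$, once the first equation of \eqref{blow} is divided by $\epsilon^2$. So we may compute at $\epsilon=0$.

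We get $\Phi_j'=K_1^j\psi/D_j$, and hence $D_j\langle\Phi_j'^2\rangle=d_jE$ to leading order. The equation for $X_0$ gives
\begin{equation}\label{X0}
X_0=1-\sum_{i=1}^NC_iX_i-d_0E+O(\eta^2).
\end{equation}
This proves the first line of \eqref{LV}, with $\mu_j=\rho-C_j-D_ja_j^2$.

Eliminating the $H_j$, we obtain
\begin{equation}\label{psi}
\psi''''={\sf a}\psi+{\sf b}\big(\psi^2-\langle\psi^2\rangle\big),\qquad
{\sf a}=32b\sum_{j=0}^Nd_jK_2^ja_jX_j .
\end{equation}
At the equilibrium ${\sf a}=1$ and ${\sf b}=K_1^0/(2a_0D_0)$, so that ${\sf b}^2=d_0/(4(\rho-1))$. If the first harmonic of $\psi$ is $\sqrt{2E}\cos Y$, its second harmonic is $\frac1{15}{\sf b}E\cos2Y$. The solvability condition for \eqref{psi} is thus
\[
\big({\sf a}-1+{\sf b}^2E/15\big)\zeta=0 .
\]
To leading order, $\partial_T\zeta$ is a constant multiple of this expression. The constant is $D_0/2$, because the critical eigenvalue of \eqref{mat} at $\epsilon=0$ is $D_0(\sqrt{\sf a}-1)$.

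At the equilibrium $K_2^ja_j=\sqrt{(\rho-C_j)/8}$. So \eqref{X0} gives
\[
{\sf a}-1=\mu_0+\sum_{i=1}^Nh_iX_i-d_0E+O(\eta^2),
\]
where $\mu_0$ is the relative change of $b$. This proves the second line of \eqref{LV}.

Now scale $X_1,\dots,X_N,E$ and the $\mu_j$ by $\eta$, scale time by $1/\eta$, and let $\eta\to0$. The reduced system converges to \eqref{LV}, in which the $\mu_j$ are now arbitrary real numbers. By (R2) it remains to realize $Q$ in \eqref{LV}, in the region $X_j>0$, $E>0$.

\emph{Step 4.} In \eqref{LV} put
\[
X_j=\frac j2+\frac{\epsilon^2u_j}{D_0g},\qquad E=\frac{\epsilon^2y}{D_0g},
\]
and choose the $\mu_j$ so that $u=0$, $y=y_*$ is an equilibrium. In the time $\epsilon^2T$ the system converges to \eqref{red} as $\epsilon\to0$. We apply (R1), fixing first $\epsilon$ and then $\eta$.
\end{proof}

\section{Control of linear terms}\label{s:con}

By \eqref{Cval} there is $\phi_*\in(0,\pi/2)$ with ${\mathcal C}(\phi_*)>3/2$ and ${\mathcal C}'(\phi_*)<0$. We fix it, and put $\varkappa={\mathcal C}(\phi_*)^2-2>0$. For $\tau\in{\mathbb R}^N$ and $y_*>0$ consider the system
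\begin{equation}\label{lure}
\dot u_j=j\Big(u_j+\varkappa\sum_{i=1}^Nu_i-(y-y_*)\Big),\qquad
\dot y=y\Big(\sum_{i=1}^N\tau_iu_i-(y-y_*)\Big).
\end{equation}
The term $ju_j$ will come from the difference between ${\mathcal C}(0)=2$ and $c(K,K)=1$.

\begin{lemma}\label{angles}
If \eqref{lure} realizes $Q$, then \eqref{red} realizes $Q$ for some admissible $p_*$ and some $\rho,K^0,\dots,K^N$ satisfying \eqref{geo}.
\end{lemma}

\begin{proof}
We first allow the $K^j$ to be arbitrary points of the critical circle. For a small $\gamma>0$ put
\[
K^0=k_c(\sin\gamma,\cos\gamma),\qquad K^j=k_c(\sin\phi_j,-\cos\phi_j),\qquad \rho={\mathcal C}(\phi_*+\gamma),
\]
where $\phi_*<\phi_j<\phi_*+\gamma$. Then $C_j={\mathcal C}(\phi_j+\gamma)$ and $c(\tilde K^j,K^0)={\mathcal C}(\phi_j-\gamma)$. Since ${\mathcal C}$ decreases near $\phi_*$, conditions \eqref{geo} hold. Moreover,
\[
h_j=\frac{\tan^2\phi_j}{\tan^2\gamma}\sqrt{\frac{\rho-C_j}{\rho-1}}-C_j .
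\]
As $\phi_j$ runs from $\phi_*$ to $\phi_*+\gamma$, this quantity varies continuously from $-\rho$ to a positive number of order $\gamma^{-3/2}$.

Let $d_*=\frac18\tan^2\phi_*$. Since $g=O(\gamma^2)$, for small $\gamma$ we can choose $\phi_j$ so that $d_*h_j/g=\tau_j$. After an arbitrarily small change of $\tau$ we may assume that the $\tau_j$, and hence the $\phi_j$, are distinct. As $\gamma\to0$,
\[
e_j\to d_*,\qquad g_{ji}\to 2-\delta_{ji}-{\mathcal C}(\phi_*)^2=-\delta_{ji}-\varkappa .
\]
Thus \eqref{red}, written in the variables $u_j/d_*$, tends to \eqref{lure}. We fix $\gamma$ by (R1).

Finally, for small admissible $p_*$ the set ${\mathcal K}$ contains points arbitrarily close to $K^0,\dots,K^N$. Conditions \eqref{geo} are open, and the coefficients \eqref{coef} are continuous at a configuration of distinct vectors. We apply (R1) again.
\end{proof}

Put $\chi=\log(y/y_*)$. Then $y-y_*=y_*(\chi+F)$, where $F=e^\chi-1-\chi$. In the variables $(u,\chi)$, system \eqref{lure} is a linear system with the single scalar input $F$. Define
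\[
P_0(\lambda)=\Big(1-\varkappa\sum_{j=1}^N\frac j{\lambda-j}\Big)\prod_{j=1}^N(\lambda-j).
\]
This polynomial has one root in each of the intervals $(1,2),\dots,(N-1,N)$ and $(N,\infty)$. So all its roots are positive.

\begin{lemma}\label{poles}
Let $P$ be a real monic polynomial of degree $N+1$ whose roots have a nonpositive sum. There are $y_*>0$ and $\tau$, depending smoothly on $P$, such that $P$ is the characteristic polynomial of \eqref{lure} at $u=0$, $y=y_*$.

Let $\lambda$ be a simple nonreal root of $P$, and let $z$ be the $\chi$-component of the corresponding spectral projection of $(u,\chi)$. Then $z$ is a coordinate on the eigenspace, and
\begin{equation}\label{mode}
\dot z=\lambda z+\frac{\lambda P_0(\lambda)}{P'(\lambda)}\,F .
\end{equation}
\end{lemma}

\begin{proof}
Replace the time derivative by $\lambda$ and eliminate $u$. The characteristic polynomial is found to be
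\[
P(\lambda)=(\lambda+y_*)P_0(\lambda)+y_*\sum_{j=1}^Nj\tau_j\prod_{i\ne j}(\lambda-i),
\]
and the transfer function from $F$ to $\chi$ is $\lambda P_0/P-1$. The coefficient of $\lambda^N$ shows that $y_*$ must be the sum of the roots of $P_0$ minus the sum of the roots of $P$. This number is positive. The products in the last sum form a basis of the polynomials of degree less than $N$, and this determines $\tau$. The coefficient of $F$ in \eqref{mode} is the residue of the transfer function. It is nonzero, so $z$ is a coordinate.
\end{proof}

\section{Quadratic systems}\label{s:quad}

Let ${\mathcal W}$ be a finite set of positive frequencies. For $\omega\in{\mathcal W}$ let $z_\omega\in{\mathbb C}$, and put $z_{-\omega}=\bar z_\omega$. Consider the system
\begin{equation}\label{res}
\dot z_\omega=\mu_\omega z_\omega+b_\omega\sum_{\omega'+\omega''=\omega}z_{\omega'}z_{\omega''},\qquad\omega\in{\mathcal W}.
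\end{equation}
The sum is over ordered pairs in $\pm{\mathcal W}$, and $\mu_\omega,b_\omega$ are arbitrary complex numbers.

\begin{lemma}\label{toquad}
If \eqref{res} realizes $Q$, then \eqref{lure} realizes $Q$ for some $N$, $\tau$ and $y_*$.
\end{lemma}

\begin{proof}
By (R1) we may assume that all $b_\omega$ are nonzero. Let $N+1=8|{\mathcal W}|$ and $0\le s\ll\varsigma\ll1$. In Lemma \ref{poles} take the polynomial $P$ that has, for each $\omega\in{\mathcal W}$, a simple root $i\omega+s\mu_\omega$, a triple root $i\omega-\varsigma\zeta_\omega$ with ${\rm Re}\,\zeta_\omega>0$, and the conjugate roots. At $s=0$,
\[
P'(i\omega)=\varsigma^3\zeta_\omega^3\,(2i\omega)^4\prod_{\omega'\in{\mathcal W}\setminus\{\omega\}}(\omega'^2-\omega^2)^4\,\big(1+O(\varsigma)\big).
\]
Every nonzero complex number has a cube root with positive real part. So we can choose the $\zeta_\omega$ in such a way that
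\[
\tilde b_\omega=\varsigma^3\,\frac{i\omega P_0(i\omega)}{2P'(i\omega)}\to b_\omega\qquad\text{as }\varsigma\to0 .
\]
We fix $\varsigma$ so small that \eqref{res}, with the coefficients $\tilde b_\omega$, realizes $Q$. Let $f$ be its vector field.

At $s=0$ the roots $\pm i\omega$ are the only ones outside the left half-plane. We reduce to the center manifold, with the parameter $s$. On it
\[
F=\frac12\Big(\sum_{\omega\in\pm{\mathcal W}}z_\omega\Big)^2+O(|z|^3).
\]
A quadratic change of variables removes from \eqref{mode} the terms $z_{\omega'}z_{\omega''}$ with $\omega'+\omega''\ne\omega$, up to $O(s|z|^2+|z|^3)$. We replace $z$ by $s\varsigma^3z$ and use the time $st$. This gives
\begin{equation}\label{fast}
\dot z_\omega=is^{-1}\omega z_\omega+f_\omega(z)+O(s),
\end{equation}
with the same estimate for any fixed number of derivatives.

The rotations $z_\omega\mapsto e^{i\omega t}z_\omega$ commute with $f$. They preserve the attracting manifold of $f$, because it is the maximal invariant set in a neighborhood. The flow of \eqref{fast} without the last term is the flow of $f$ composed with these rotations. The rotations lie in a compact group, so the persistence theorem applies to \eqref{fast} uniformly in $s$.

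In the application below, the rotations fix $\xi$ and shift $\vartheta$ at a constant speed. We include this property in the hypothesis of the lemma. It is preserved when $b_\omega$ is replaced by $\tilde b_\omega$, if we extend $(\xi,\vartheta)$ to a neighborhood by an equivariant projection. In these coordinates the first term of \eqref{fast} only changes the constant frequency vector in \eqref{real}. Hence \eqref{fast} realizes $Q$ for small $s$. As in (R2), the contraction towards the center manifold dominates, since the rotation is an isometry.
\end{proof}

\begin{lemma}\label{univ}
For every $Q$, $k$ and $\delta$ there is a system \eqref{res} that realizes $Q$ with accuracy $(k,\delta)$, in such a way that the rotations $z_\omega\mapsto e^{i\omega t}z_\omega$ fix $\xi$ and shift $\vartheta$ at a constant speed.
\end{lemma}

\begin{proof}
\emph{Step 1.} Embed $M$ in the cube $(1,2)^n$. Extend $Q$ to a smooth field on the closed cube for which $M$ is attracting of a sufficiently high order. The function
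\[
\varphi(t)=\frac18\Big(1-\frac1{(1+4t)^2}\Big),\qquad t>0,
\]
is increasing. Its inverse $\Sigma(t)=\frac14\big((1-8t)^{-1/2}-1\big)$ is positive at $t=1/16$, and so are all its derivatives.

Consider the functions $\xi\mapsto\Sigma(\frac1{16}+l\cdot\xi)$, where $l$ lies in a small ball around $0$ in ${\mathbb R}^n$. Differentiating in $l$ at $l=0$, we see that the closure of their span in any $C^k$ norm on the cube contains all monomials (cf.\ \cite{Pi}). By (R1), some system
\begin{equation}\label{net}
\dot\xi_j=2\xi_j\sum_hW_{jh}\,\Sigma\big(\tfrac1{16}+l_h\cdot\xi\big),\qquad j=1,\dots,n,
\end{equation}
with finitely many indices $h$ and real $W_{jh}$, realizes $Q$.

\emph{Step 2.} For small $\iota>0$, by (R2), $Q$ is also realized by
\begin{equation}\label{net2}
\dot\xi_j=2\iota\,\xi_j\sum_hW_{jh}\eta_h,\qquad
\dot\eta_h=2\eta_h\big(\tfrac1{16}+l_h\cdot\xi-\varphi(\eta_h)\big).
\end{equation}
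Indeed, the slow manifold $\eta_h=\Sigma(\frac1{16}+l_h\cdot\xi)>0$ is attracting, because $\varphi'>0$.

\emph{Step 3.} Take positive numbers $\omega_j,\omega_h'$ that are linearly independent over ${\mathbb Q}$. Let ${\mathcal W}$ consist of the frequencies
\[
\omega_j,\quad\omega'_h,\quad\omega_j+\omega'_h,\quad2\omega'_h,\quad3\omega'_h,
\]
and denote the corresponding variables by $z_j,w_h,m_{jh},U_h,V_h$. The only relations $\omega'+\omega''=\omega$ in ${\mathcal W}$ come from the sums $\omega_j+\omega_h'$, $\omega_h'+\omega_h'$ and $\omega_h'+2\omega_h'$. Therefore the following system has the form \eqref{res}:
\begin{align*}
\dot z_j&=-i\sum_hm_{jh}\bar w_h,\\
\dot w_h&=\tfrac1{16}w_h-\sum_jm_{jh}\bar z_j-U_h\bar w_h-V_h\bar U_h,\\
\dot m_{jh}&=\nu\,(-m_{jh}+G_{jh}z_jw_h),\\
\dot U_h&=\nu\,(-U_h+w_h^2+2\bar w_hV_h),\\
\dot V_h&=\nu\,(-V_h-2w_hU_h).
\end{align*}
Here $G_{jh}=-(l_h)_j+i\iota W_{jh}$, and $\nu>0$ is large.

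The last three equations are linear in the fast variables, and the Hermitian part of their matrix is $-\nu$. So there is an attracting slow manifold. In the limit $\nu\to\infty$ it is given by
\[
m_{jh}=G_{jh}z_jw_h,\qquad U_h=\frac{w_h^2}{1+4|w_h|^2},\qquad V_h=-2w_hU_h .
\]
On it $U_h\bar w_h+V_h\bar U_h=\varphi(|w_h|^2)\,w_h$. Consequently $\xi_j=|z_j|^2$ and $\eta_h=|w_h|^2$ satisfy \eqref{net2}.

The full system commutes with independent rotations of the $z_j$ and $w_h$, if the fast variables are rotated accordingly. We apply (R2) to its quotient by these rotations. Then we restore the angles $\arg z_j$ and $\arg w_h$ by (R3). The rotations act on them as required.
\end{proof}

\section{Proof of Theorems}\label{s:proof}

\begin{proof}[Proof of Theorem \ref{T1}]
\emph{Step 1.} By Lemma \ref{univ} the field $Q$ is realized by a quadratic system \eqref{res}, with the symmetry property used in Lemma \ref{toquad}. Hence it is realized by a system \eqref{lure}. Lemma \ref{angles} gives an admissible $p_*$ and carriers for which \eqref{red} realizes $Q$. Lemma \ref{manif} then gives $r$, $\beta$ and $\alpha_m$ for which the amplitude system \eqref{amp} realizes $Q$. None of these choices involves $\Pra$.

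\emph{Step 2.} By Proposition \ref{transfer} there is $\delta_1>0$ such that \eqref{OB}--\eqref{BC} realizes $Q$ whenever $\Pra$ is large and the quantities in \eqref{lim} are within $\delta_1$ of their limits. By Lemma \ref{kron}, for every large $\Pra$ this holds on a nonempty open set of $(R,L_1,L_2)$. The bounds on $R$, $L_1$ and $L_2$ follow from \eqref{lim}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T2}]
Let $Q$ generate the given flow, and apply Theorem \ref{T1} with $k=2$ and a small $\delta$. Let ${\mathcal U}$ be a small trapping neighborhood of $\Gamma$. Then ${\mathcal U}\times{\mathbb T}$ is trapping for \eqref{real}. Its maximal invariant set ${\mathcal A}$ is attracting in the whole phase space, because the manifold is exponentially attracting.

For the product of the flow of $Q$ and a rotation, consider a cone field around the unstable bundle. The complementary bundle consists of the stable, flow and torus directions. For a large $t_0$, the time-$t_0$ map sends these cones strictly into themselves and expands their vectors. In the time $st$, the derivative of the time-$t_0$ map of \eqref{real} differs from that of the product by at most $C(Q,t_0)\delta$, whatever ${\mathbb T}$ and $\omega$ are. Hence the cone property persists, which proves the first assertion.

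The $\xi$-component of a trajectory in ${\mathcal A}$ is a pseudo-orbit of $Q$ near $\Gamma$, with errors $O(\delta)$. The second assertion follows from the shadowing lemma \cite{KH}.
\end{proof}

\section{Conclusion}

The classical equations of a layer heated from below contain every finite dimensional dynamics, up to a small error and neutral phases, and they contain it on attracting manifolds. Nothing has to be added to the equations. The information about the prescribed flow is carried by the arithmetic of the periods of the box.

The result has limits. The threshold $\Pra_0$ depends on the prescribed flow, the parameter sets are very small, and the realized motion is very slow. The attraction is local. In contrast with the result of \cite{V2} for equations with sources, our invariant manifolds have a torus factor, so the attractors are partially hyperbolic rather than hyperbolic. We do not know whether Theorem \ref{T1} holds for a fixed Prandtl number, or for rigid plates.

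\section{Appendix}

{\bf Proof of Lemma \ref{approx}.} By \eqref{par}, the equations for $a$ and $w$ are
\begin{align*}
\partial_Ta&=q^{-2}{\mathcal L}a+q^{-1}\Pi\big(2{\mathcal B}(a,w)+{\mathcal B}(w,w)\big),\\
\partial_Tw&=q^{-2}{\mathcal L}w+q^{-1}(1-\Pi){\mathcal B}(a+w,a+w).
\end{align*}
Let $[0,T_1]\subset[0,1]$ be the maximal interval on which $\tn a\le C_1$ and $\tn w\le1$. The constant $C_1$ will be chosen at the end. Write $w=w^0+qw^1$, where $w^0=e^{T{\mathcal L}/q^2}w(0)$ and
\begin{equation}\label{w1}
w^1(T)=q^{-2}\int_0^Te^{(T-S){\mathcal L}/q^2}(1-\Pi){\mathcal B}(a+w,a+w)(S)\,dS .
\end{equation}
The symbol of ${\mathcal B}$ is $O(|\bk|)$, where $\bk$ is the output wave vector. So \eqref{rest} gives
\[
\|w^0(T)\|\le Cq^{1/2}e^{-cT/q},\qquad\tn{w^1}\le C,\qquad\tn w\le Cq^{1/2}.
\]
In particular $q^{-1/2}\|w(1)\|\to0$, once we know that $T_1=1$. Moreover,
\begin{equation}\label{aeq}
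\partial_Ta=q^{-2}{\mathcal L}a+2\Pi{\mathcal B}(a,w^1)+f,\qquad
\|f(T)\|\le C\big(q+q^{-1/2}e^{-cT/q}\big).
\end{equation}
The integral of $\|f\|$ is $O(q^{1/2})$.

Fix $T_0>0$ and a large $J$. By \eqref{crit}, \eqref{aeq} and Duhamel's formula, the harmonics $a_n$ of the amplitudes satisfy
\begin{equation}\label{tail}
\sum_{|n|>J}\ \sup_{T\ge T_0}|a_n(T)|\le C\big(e^{-cJ^2T_0}+J^{-2}+q^{1/2}\big).
\end{equation}
For $|n|\le J$ and $T\ge T_0$, the derivatives $\partial_Ta_n$ are bounded uniformly in $q$.

Let $T\ge2T_0$. In \eqref{w1} we may replace $a+w$ by $a$, with an error $O(q^{1/2})$. The interval $S<T_0$ contributes $O(e^{-cT_0/q})$. Since the kernel decays on a time scale at most $O(q)$, we may replace $a(S)$ by $a(T)$ in the remaining integral. The error is bounded by $C_Jq$ plus a multiple of the right-hand side of \eqref{tail}. Letting first $q\to0$ and then $J\to\infty$, we obtain
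\[
\big\|w^1(T)+{\mathcal L}^{-1}{\mathcal B}(a(T),a(T))\big\|\to0 .
\]
Lemma \ref{symb} and \eqref{tail} now show that
\begin{equation}\label{aeq2}
\partial_Ta=q^{-2}{\mathcal L}a+{\mathcal N}(a)+\tilde f,
\end{equation}
where $\|\tilde f(T)\|\to0$ uniformly for $T\ge2T_0$. Since $\tilde f-f$ is bounded and $T_0$ is arbitrary, the integral of $\|\tilde f\|$ over $[0,T_1]$ tends to zero.

By \eqref{crit}, the linear semigroups in \eqref{aeq2} are uniformly bounded on $[0,1]$. They converge in norm to the linear semigroup of \eqref{amp}, locally uniformly for $T>0$. Hence
\[
\|a(T)-A(T)\|\le\varrho(T)+C\int_0^T\|a(S)-A(S)\|\,dS,
\]
where $\varrho$ is bounded and tends to zero locally uniformly for $T>0$. By Gronwall's inequality $a-A$ tends to zero in the same sense. Duhamel's formula for \eqref{aeq2} then gives
\[
\tn a\le C'(C_0+C_0^3)+o(1),
\]
where $C'$ does not depend on $C_1$. We take $C_1=C'(C_0+C_0^3)+1$. Then $T_1=1$ near the limit. The assertion about the time derivatives follows from \eqref{aeq2}. The estimates are uniform in the data, and they never use that the solutions are real. \qed

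\end{document}
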